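\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}

\title{The effective boundary conditions of thin layers\\ in time-dependent electromagnetic scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A generalized impedance boundary condition replaces a thin layer on a scatterer by a relation between the tangential traces of the fields. We determine all relations that arise in this way for the time-dependent Maxwell's equations. The layers cover a perfect conductor, have thickness $\delta\to0$ and permeability at most $\mu$, and are otherwise arbitrary. Let $\delta\mu\to m$. For $m=\infty$, on any Lipschitz obstacle with connected boundary, the limit conditions are exactly the causal, passive and reciprocal ones, including those that are nonlocal in space and time. For $m<\infty$, on a smooth obstacle, there is exactly one further restriction: on divergence-free surface currents, the impedance at a real Laplace parameter $s$ is at most $ms$, its value in the Engquist--N\'ed\'elec model. Every admissible condition is attained with one homogeneous, isotropic, lossless and non-dispersive coating of small permittivity, by designing only the shape of the metal. The fields then converge in the energy norm on the whole exterior domain. A corresponding characterization is proved at fixed thickness.
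\end{abstract}

\section{Introduction}

This paper asks which boundary conditions can describe electromagnetic scattering from a thin layer when nothing is assumed about the microstructure of the layer.

\subsection{Time-dependent Maxwell's equations outside an obstacle}

Let $D\subset\R^3$ be a bounded Lipschitz domain with connected boundary $\Gamma$. Let $\Omega=\R^3\setminus\overline D$, and let the unit normal $\nu$ point into $\Omega$. In units in which the exterior permittivity and permeability equal one, the total fields satisfy
\begin{equation}\label{mw}
\pt E-\curl H=f_1,\qquad \pt H+\curl E=f_2\qquad\text{in }\Omega,
\end{equation}
with zero initial values. An incident wave that starts away from the obstacle is a special case. One multiplies the total field by a function of time that rises from $0$ to $1$ before the wave reaches $\Gamma$.

\subsection{Thin layers and generalized impedance boundary conditions}

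A layer beneath $\Gamma$ is commonly modelled by a condition
\begin{equation}\label{gibc}
E_T=Z(\pt)(\nu\times H)\qquad\text{on }\Gamma,
\end{equation}
where $E_T$ is the tangential component and $Z(\pt)$ is the temporal convolution with Laplace symbol $Z(s)$. For a coating of thickness $\delta$ and material constants $\eps,\mu$ on a smooth perfect conductor, Engquist \& N\'ed\'elec \cite{EN} obtained
\begin{equation}\label{EN}
Z(s)=\delta\bigl(\mu s-(\eps s)^{-1}\nabla_\Gamma\operatorname{div}_\Gamma\bigr).
\end{equation}
For a good conductor, $Z(s)$ is a multiple of $s^{1/2}$ to leading order \cite{HJN}.

Nick, Kov\'acs \& Lubich \cite{NKL} developed a well-posedness theory and a convergent numerical method for \eqref{gibc}, assuming only that $Z$ is analytic, polynomially bounded and of positive type. Their framework leads to two questions. Is every thin layer described by a condition of positive type? And which of these conditions actually come from layers?

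\subsection{Previous related work}

Effective conditions have been derived for particular structures, among them coatings \cite{EN,HJ}, periodic arrays of conductors \cite{DH,SW1} and critically scaled wires \cite{SW2}. On the abstract side, Eller \& Karabash \cite{EK} parametrize the m-dissipative boundary conditions of the Maxwell operator by contractions. We use a frequency-dependent version of this parametrization. Analyticity and positivity of the boundary response of a passive body are established in \cite{CWM}. Rozanov \cite{Roz} bounded the bandwidth of a planar metal-backed absorber in terms of the product of thickness and static permeability. These works do not identify the set of all attainable conditions.

For static conductivity and elasticity, the set of all limits of high-contrast media was found by Camar-Eddine \& Seppecher \cite{CS1,CS2}. We follow their strategy of passing through discrete networks. Milton \& Seppecher \cite{MS} proposed to carry out this programme for Maxwell's equations. They introduced electromagnetic circuits at a fixed frequency, in a formal way, and left open whether such circuits generate all possible macroscopic behaviour. That work is the closest to ours. We also borrow two classical engineering ideas: the synthesis of positive real matrices from resonators and ideal transformers, due to Foster and Cauer (see \cite{New}), and the expulsion of magnetic flux by densely packed conductors.

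\subsection{Contributions of this paper}

We answer both questions, for all frequencies at once. Consider layers of thickness $\delta\to0$ and permeability at most $\mu$ on a perfect conductor, with $\delta\mu\to m\in[0,\infty]$. They may be inhomogeneous, anisotropic, lossy and dispersive, and may contain arbitrary metal structures. Their material tensors are symmetric. Our main result, Theorem~\ref{thm:thin}, says the following.
\begin{itemize}
\item A subsequence always has an effective boundary condition. It is causal, passive and reciprocal. If $m<\infty$, it also satisfies an inequality which, for conditions of the form \eqref{gibc}, reads
\begin{equation}\label{roz}
\int_\Gamma\varphi\cdot Z(s)\varphi\le ms\int_\Gamma|\varphi|^2\qquad\text{for }s>0\text{ and real }\varphi\text{ with }\operatorname{div}_\Gamma\varphi=0 .
\end{equation}
\item There is no other restriction. Every such condition is a limit of layers that consist of perfect conductor and one homogeneous lossless medium.
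\end{itemize}
Thus the setting of \eqref{EN}, with the shape of the metal left free, already generates every possible thin-layer model, and \eqref{EN} is extremal in \eqref{roz}. For $m<\infty$ we assume that $\Gamma$ is smooth. Theorem~\ref{thm:fixed} gives the corresponding result at fixed thickness on Lipschitz obstacles.

The main work is the construction of a metal sheet that adds a prescribed nonlocal admittance to a given coating. The construction needs a small permittivity; Remark~\ref{rem:scope} discusses this limitation.

\subsection{Outline}

Section~\ref{sec:frame} introduces the trace space and the class of boundary conditions. Section~\ref{sec:harm} treats the time-harmonic problem. It proves compactness of the class and reduces the realization problem to finitely many resonators. Section~\ref{sec:sheet} constructs the metal sheet. Section~\ref{sec:time} returns to the time domain and proves the two characterizations.

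\section{Framework and analytical background}\label{sec:frame}

\subsection{The trace space and a collar of the boundary}

The map $\gamma:E\mapsto E_T$ extends to bounded surjections from $H(\curl,\Omega)$ and from $H(\curl,D)$ onto one Hilbert space $X$. In both cases its kernel is the closure of the test functions \cite{BCS}. We give $X$ the quotient norm $\|\cdot\|$ of $H(\curl,\Omega)$ and write $(\cdot,\cdot)$ for its inner product. Inner products are antilinear in the first argument, and those of $L^2$ carry the domain as a subscript. The surface current $\nu\times H$ of $H\in H(\curl,\Omega)$ is represented by the element $j\in X$ with
\begin{equation}\label{j}
(\gamma v,j)=(\curl v,H)_\Omega-(v,\curl H)_\Omega\qquad\text{for all }v\in H(\curl,\Omega).
\end{equation}
With $e=\gamma E$, the power that enters the obstacle is $\Re(e,j)$.

\begin{lemma}
There are a smooth, closed, connected, oriented surface $M$ and a bi-Lipschitz map $\Phi$ from $M\times[0,1]$ onto a neighbourhood of $\Gamma$ in $\overline D$ with $\Phi(M\times\{0\})=\Gamma$.
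\end{lemma}
\begin{proof}
Cover $\Gamma$ by finitely many cylinders in which $D=\{x_3^{(l)}<\psi_l\}$ with Lipschitz functions $\psi_l$. With a smooth partition of unity near $\Gamma$, put $V=\sum\chi_l\nabla x_3^{(l)}$ and $b=\sum\chi_l(x_3^{(l)}-\psi_l)$. Then $V\cdot\nu$ has a positive lower bound almost everywhere on $\Gamma$. Hence so has $V\cdot\nabla b$ near $\Gamma$, and so has $V\cdot\nabla b'$ for a fine mollification $b'$ of $b$. For small $t>0$ and $b'$ close enough to $b$, the set $M=\{b'=-t\}$ is a smooth surface in $D$ transversal to $V$. Both functions increase at a rate bounded from below along the flow $\varphi$ of $V$. So the flow line through $x\in M$ meets $\Gamma$ once, at a time $T(x)>0$ that is Lipschitz in $x$, and every point of $\Gamma$ is reached. Set $\Phi(x,z)=\varphi_{(1-z)T(x)}(x)$.
\end{proof}

In the collar we regard fields as $1$-forms $E=E_M+E_z\,dz$ on $M\times(0,1)$. Pull-back by $\Phi$ preserves $H(\curl)$ and turns $\curl$ into $d$. Hence $X$ is, with an equivalent norm, the space of $1$-forms $e$ on $M$ such that $e$ and $de$ are in $H^{-1/2}$. Smooth forms are dense in $X$, and $\langle e,v\rangle=\int_Me\wedge v$ extends to a continuous non-degenerate bilinear form on $X\times X$; see \cite[Section~5.4]{Ned}. By Rellich's theorem, $X^0=\{e\in L^2:de\in L^2\}$ is compactly embedded in $X$.

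We have $\iota_zdE=\partial_zE_M-d_ME_z$. Differentiating $\theta(z)\int_ME_M\wedge v$ therefore gives
\begin{equation}\label{green}
\langle\gamma E,v\rangle=\int_0^1\!\!\int_M\bigl(-\theta'E_M\wedge v-\theta\,\iota_zdE\wedge v+\theta E_z\,dv\bigr)\,dz
\end{equation}
for $v\in X^0$ and Lipschitz $\theta$ with $\theta(0)=1$, $\theta(1)=0$. This holds first for smooth $E$ and then, by density, for all $E\in H(\curl,D)$.

\subsection{Passive reciprocal boundary conditions}

Let $\cP$ be the set of analytic families $S(s):X\to X$, $\Re s>0$, with
\[
\|S(s)\|\le1,\qquad S(s)^*=S(\bar s),\qquad \overline{S(s)w}=S(\bar s)\bar w .
\]
A pair $(e,j)$ \emph{obeys $S$ at $s$} if
\begin{equation}\label{bc}
e-j=S(s)(e+j),\qquad\text{that is,}\qquad e=R(s)(e+j)\quad\text{with }R=\tfrac12(I+S).
\end{equation}
The bound on $S$ is equivalent to passivity, $\Re(e,j)\ge0$. Together with analyticity it makes $S(\pt)$ causal. The other two properties express reciprocity and preservation of real fields.

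An admittance condition $j=Y(s)e$ with $\Re Y\ge0$ corresponds to $R=(I+Y)^{-1}$. The impedance operators of \cite[Section~2.2]{NKL} are also covered, provided they are real, symmetric and of positive type for all $\Re s>0$. Indeed, $I+Z(s)$ is then coercive on the form domain of $Z$, and $R=I-(I+Z)^{-1}$.

We write $S_n\to S$ if $S_n(s)\to S(s)$ strongly for all $\Re s>0$. By Vitali's theorem it suffices to check this for rational $s>0$ and a countable dense set of real vectors. So the convergence comes from a metric $d_\cP$.

For a bounded, nonnegative, real quadratic form $q$ on $X$, let
\[
\cP(q)=\{S\in\cP:\ q(e)\le s\,(e,j)\ \text{ whenever } s>0\text{ and }(e,j)\text{ obeys $S$ at $s$}\}.
\]
In particular, $\cP(0)=\cP$.

\subsection{Coated obstacles}

A \emph{coated obstacle} consists of a closed set $K\subset\overline D$, the perfect conductor, and of complex symmetric matrix functions $\eps(x,s)$ and $\mu(x,s)$. These are analytic in $s$ with values in $L^\infty(D)$ and real for $s>0$. For each $s$, the Hermitian parts of $s\eps$ and $s\mu$ are uniformly positive definite. The obstacle is \emph{homogeneous} if $\eps$ and $\mu$ are positive constants. It has \emph{permeability at most $\mu_0$} if $\mu(x,s)\le\mu_0I$ for all $s>0$. Put
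\begin{gather*}
V_K=\{E\in H(\curl,D):E=0\text{ a.e. on }K\},\\
a^D_s(v,E)=(v,s\eps E)_D+(\curl v,(s\mu)^{-1}\curl E)_D .
\end{gather*}
For $w\in X$ let $R(s)w=\gamma E$, where $E\in V_K$ is the Lax--Milgram solution of
\[
(\gamma v,\gamma E)+a^D_s(v,E)=(\gamma v,w)\qquad\text{for all }v\in V_K .
\]
With $e=\gamma E$ and $j=w-e$, this says $(\gamma v,j)=a_s^D(v,E)$. That is the weak form of Maxwell's equations in $D\setminus K$, coupled to the exterior through continuous tangential traces. Hence $S=2R-I$ belongs to $\cP$, and imposing \eqref{bc} is equivalent to solving the full transmission problem. We call $S$ the boundary condition of the obstacle.

For a compact, possibly empty set $K_0\subset D$ and $\mu_0>0$, the \emph{magnetostatic energy}
\[
q_{K_0,\mu_0}(e)=\inf\{\mu_0^{-1}\|\curl E\|_D^2:\ E\in V_{K_0},\ \gamma E=e\}
\]
is a bounded quadratic form on $X$. If $K\supset K_0$ and the permeability is at most $\mu_0$, then $s(e,j)=s\,a_s^D(E,E)\ge q_{K_0,\mu_0}(e)$ for $s>0$. Thus
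\begin{equation}\label{nec}
S\in\cP(q_{K_0,\mu_0}).
\end{equation}

For real $s$ and $w$, the field $E$ above minimizes $\|\gamma E\|^2+a_s^D(E,E)-2(w,\gamma E)$. We can therefore use the following form of Mosco's criterion \cite{Mos}, in which all spaces are real.

\begin{lemma}\label{lem:mosco}
Let $\cE_n$ be nonnegative quadratic forms on spaces $V_n$ with linear maps $\gamma:V_n\to X$, and let $Y\ge0$ be a bounded self-adjoint operator on $X$. Assume:
\begin{itemize}
\item[(i)] $\gamma E_n\rightharpoonup e$ along a subsequence implies $\liminf\cE_n(E_n)\ge(e,Ye)$ along it;
\item[(ii)] for each $e$ in a dense subset of $X$ there are $E_n\in V_n$ with $\gamma E_n\to e$ and $\limsup\cE_n(E_n)\le(e,Ye)$.
\end{itemize}
If $E_n$ minimizes $J_n(E)=\|\gamma E\|^2+\cE_n(E)-2(w,\gamma E)$, then $\gamma E_n\to(I+Y)^{-1}w$ strongly.
\end{lemma}
\begin{proof}
Since $J_n(E_n)\le0$, the traces are bounded. Let $e$ be the weak limit of a subsequence and $J(e)=\|e\|^2+(e,Ye)-2(w,e)$. By (i), (ii) and the continuity of $J$,
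\[
J(e)\le\liminf J_n(E_n)\le\limsup J_n(E_n)\le\min J .
\]
So $e=(I+Y)^{-1}w$ and equality holds throughout. By (i) this forces $\|\gamma E_n\|\to\|e\|$.
\end{proof}

\section{Time-harmonic Maxwell's equations}\label{sec:harm}

In this section we show that the exterior problem is well-posed for every $S\in\cP$ and that no limit leaves this class. We then find a dense set of simple conditions in $\cP(q)$, and compute the magnetostatic energy of a thin layer.

\subsection{Well-posedness with passive boundary conditions}

\begin{lemma}\label{lem:solve}
Let $S\in\cP$ and $\Re s>0$. Let $\Lambda$ be bounded on $X$ with $\Re(e,\Lambda e)\ge c\|e\|^2$, $c>0$. For each $b\in X$ exactly one pair $(e,j)$ obeys $S$ at $s$ and satisfies $\Lambda e+j=b$. It is given by
\[
e=Gb,\qquad G=R\bigl(I+(\Lambda-I)R\bigr)^{-1}=\bigl(I+R(\Lambda-I)\bigr)^{-1}R,\qquad\|G\|\le1/c .
\]
If $S_n\to S$, then $G_n\to G$ strongly.
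\end{lemma}
\begin{proof}
The operator $T=(I-\Lambda)(I+\Lambda)^{-1}$ has norm less than one. The equation $\Lambda e+j=b$ is equivalent to $e+j=T(e-j)+(I+T)b$. Hence $w=e+j$ is determined by $(I-TS)w=(I+T)b$. The Neumann series gives existence, uniqueness and strong continuity in $S$. The formulas follow from $b=(I+(\Lambda-I)R)w$, and the bound from $c\|e\|^2\le\Re(e,b)$.
\end{proof}

\begin{proposition}\label{prop:wp}
For $S\in\cP$, $\Re s>0$ and $F=(f_1,f_2)\in L^2(\Omega)^6$, the equations
\[
sE-\curl H=f_1,\qquad sH+\curl E=f_2\qquad\text{in }\Omega
\]
with \eqref{bc} have a unique solution $(E,H)=\cU(s)F\in H(\curl,\Omega)^2$. The family $\cU$ is analytic, determines $S$, and satisfies $\|\cU(s)F\|_\Omega\le\|F\|_\Omega/\Re s$. If $S_n\to S$, then $\cU_n(s)F\to\cU(s)F$ in $H(\curl,\Omega)^2$.
\end{proposition}
\begin{proof}
Put $a_s(v,E)=s(v,E)_\Omega+s^{-1}(\curl v,\curl E)_\Omega$. By \eqref{j}, the equations are equivalent to $H=s^{-1}(f_2-\curl E)$ and
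\[
a_s(v,E)+(\gamma v,j)=(v,f_1)_\Omega+s^{-1}(\curl v,f_2)_\Omega\qquad\text{for all }v\in H(\curl,\Omega).
\]
Write $E=E_0+\Pi(s)e$. Here $E_0$ solves the problem with zero trace, and $\Pi(s)e$ has trace $e$ and is $a_s$-orthogonal to all fields with zero trace. Define $\Lambda(s)$ by $(\gamma v,\Lambda(s)e)=a_s(v,\Pi(s)e)$. This family is analytic, real and coercive, and $\Lambda(s)^*=\Lambda(\bar s)$.

The problem becomes $\Lambda(s)e+j=b$, where $b$ depends only on $F$ and $s$, so Lemma~\ref{lem:solve} applies. Every $b\in X$ occurs, since the right-hand side above is an arbitrary bounded functional of $v$. Hence $\cU(s)$ determines all pairs that obey $S$ at $s$. The bound follows from the identity
\[
\Re s\,\|(E,H)\|_\Omega^2+\Re(e,j)=\Re\bigl((E,H),F\bigr)_\Omega .\qedhere
\]
\end{proof}

\subsection{Compactness}

\begin{theorem}[Compactness of the class of boundary conditions]\label{thm:compact}
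Every sequence $S_n\in\cP$ has a subsequence for which there is $S\in\cP$ with the following properties, for all $\Re s>0$.

(a) For each $F$, $\cU_n(s)F\to\cU(s)F$ weakly in $H(\curl,\Omega)^2$ and in $L^2$ on compact subsets of $\Omega$.

(b) For each pair $(e,j)$ obeying $S$ at $s$ there are bounded pairs $(e_n,j_n)$ obeying $S_n$ at $s$ with $e_n\rightharpoonup e$ and $\limsup\Re(e_n,j_n)\le\Re(e,j)$.
\end{theorem}
\begin{proof}
The operators $G_n(s)$ of Lemma~\ref{lem:solve} for $\Lambda=\Lambda(s)$ are analytic and locally uniformly bounded. They are real and satisfy $G_n(s)^*=G_n(\bar s)$. Since $X$ is separable, Montel's theorem gives a subsequence that converges in the weak operator topology to a family $G(s)$ with the same properties.

For $b\in X$ put $e_n=G_nb$, $j_n=b-\Lambda e_n$ and $e=Gb$, $j=b-\Lambda e$. The form $\Re(e,\Lambda e)$ is weakly lower semicontinuous, and hence
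\begin{equation}\label{usc}
0\le\limsup\Re(e_n,j_n)\le\Re(e,b)-\Re(e,\Lambda e)=\Re(e,j).
\end{equation}
Consider the map $L=I-(\Lambda-I)G$, which sends $b$ to $e+j$. By \eqref{usc}, $\|e\|^2+\|j\|^2\le\|Lb\|^2$, so $L(s)$ is bounded from below. Its adjoint is $I-G(\bar s)(\Lambda(\bar s)-I)$. This is injective because $L(\bar s)$ is, as $I-AB$ and $I-BA$ are injective together. So $L$ is invertible.

Put $R=GL^{-1}=(I-G(\Lambda-I))^{-1}G$. These two expressions show that $R$ is analytic and real with $R(s)^*=R(\bar s)$. By \eqref{usc}, $S=2R-I$ is a contraction. The pairs that obey $S$ are precisely the pairs $(e,j)$ above, which gives (b).

The electric fields differ by $\Pi(s)(e_n-e)$, which gives the weak convergence in (a). The differences of both fields solve $(s^2-\Delta)u=0$ in $\Omega$. Interior regularity gives the local strong convergence.
\end{proof}

\subsection{Reduction to finitely many resonators}

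\begin{lemma}\label{lem:foster}
Consider the admittances defined by
\begin{equation}\label{foster}
(e,Y(s)e)=s^{-1}q(e)+\sum_{i}y_i(s)\,|\langle e,v_i\rangle|^2,\qquad y_i(s)=\frac{s}{s^2+\omega_i^2},
\end{equation}
with finitely many $\omega_i>0$ and real smooth $1$-forms $v_i$. The corresponding conditions form a dense subset of $\cP(q)$.
\end{lemma}
\begin{proof}
They clearly belong to $\cP(q)$. Let $S\in\cP(q)$ and write $q(e)=(e,Y_0e)$.

(a) \emph{Reduction to a bounded admittance.} Let $t>0$. Lemma~\ref{lem:solve} with $\Lambda=(t/s)I$ shows that every $e\in X$ is uniquely of the form $e=e'+(s/t)j$ with $(e',j)$ obeying $S$ at $s$. The operator $Y^t(s):e\mapsto j$ equals $\Lambda-\Lambda G\Lambda$, so it is analytic and real with $Y^t(s)^*=Y^t(\bar s)$. Moreover, $\Re(e,j)\ge\Re s\,\|j\|^2/t$, which gives $\Re Y^t\ge0$ and $\|Y^t(s)\|\le t/\Re s$. For $s>0$, the triangle and Cauchy--Schwarz inequalities give
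\[
s(e,j)\ge q(e')+t\|e-e'\|^2\ge q(e)/c_t,\qquad c_t=1+\|Y_0\|/t .
\]
So the admittance $c_tY^t$ defines an element of $\cP(q)$.

It tends to $S$ as $t\to\infty$. Indeed, if $e+c_tj=w$ with $j=Y^te$, then $\|j\|\le\|w\|$ and $e'+j=w-(c_t-1+s/t)j\to w$. Hence $e'\to R(s)w$, and so $e\to R(s)w$. We may thus assume that $S$ has an admittance with $Y_0\le sY(s)\le C$ for $s>0$.

(b) \emph{Reduction to a finite sum.} Let $P$ be a real orthogonal projection of finite rank. The matrix function $PY(s)P$ is positive real and symmetric, and $sPY(s)P$ is bounded for $s>0$. By the Herglotz--Cauer representation \cite{New},
\[
PY(s)P=\int_{[0,\infty)}\frac{s}{s^2+\omega^2}\,d\Sigma(\omega)
\]
with a finite measure $\Sigma$ whose values are real positive semidefinite matrices. Letting $s\downarrow0$ gives $\Sigma(\{0\})\ge PY_0P$. Hence $P(Y(s)-Y_0/s)P$ has a representation of the same kind.

Approximate its measure weakly by finitely many atoms in $(0,\infty)$, and write their weights as sums of matrices of rank one. The resulting functionals on $X$ can be approximated in norm by $\langle\cdot,v_i\rangle$ with smooth $v_i$. Finally, $Y_0/s+P(Y(s)-Y_0/s)P\to Y(s)$ strongly as $P\uparrow I$. In each step, strong convergence of the admittances for $s>0$ implies convergence in $\cP$, because $\|(I+Y)^{-1}\|\le1$.
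\end{proof}

\subsection{The magnetostatic energy of a thin layer}

Let $K^\delta=\{x\in D:\dist(x,\Gamma)\ge\delta\}$ and $q^\delta=q_{K^\delta,1}$. If $\Gamma$ is smooth, we take $M=\Gamma$, let $z$ be the distance from $\Gamma$ in a sufficiently short collar, and put
\[
N(e)=\sup\{|\langle e,v\rangle|:\ v\text{ smooth},\ dv=0,\ \|v\|_{L^2(\Gamma)}\le1\}.
\]
For smooth $e$ with Hodge decomposition $e=dp+e^0$, $\operatorname{div}_\Gamma e^0=0$, we have $N(e)=\|e^0\|_{L^2(\Gamma)}$.

\begin{lemma}\label{lem:static}
(a) For every smooth form $e$, $\delta q^\delta(e)$ stays bounded as $\delta\to0$.

(b) Let $\Gamma$ be smooth. Then $N^2$ is a bounded quadratic form on $X$, and for small $\delta$
\[
N(e)^2\le(1+C\delta)\,\delta q^\delta(e)\qquad\text{for all }e\in X .
\]
For smooth $e$ we have $\delta q^\delta(e)\to N(e)^2$. If $N(e)=0$, then $q^\delta(e)=0$.
\end{lemma}
\begin{proof}
For (a) use $E=(1-z/(c\delta))_+\,e$, with $c$ so small that $E$ vanishes on $K^\delta$.

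In (b), the metric of the layer is the product metric up to a factor $1+O(\delta)$. For $E\in V_{K^\delta}$ and $dv=0$, formula \eqref{green} gives $\langle\gamma E,v\rangle=-\int_0^\delta\int_\Gamma\iota_zdE\wedge v\,dz$. The Cauchy--Schwarz inequality yields the estimate, and with it the boundedness of $N$. For smooth $e$ take $E=\theta e^0+d(\theta p)$ with $\theta=(1-z/\delta)_+$. Then $\delta\|\curl E\|_D^2=\|e^0\|^2_{L^2(\Gamma)}+O(\delta)$. If $N(e)=0$, then $e=dp$ with $p\in H^{1/2}(\Gamma)$. The gradient of an $H^1$ extension of $p$ that vanishes on $K^\delta$ has zero energy.
\end{proof}

\section{Realization by a perfectly conducting sheet}\label{sec:sheet}

This section proves the converse of \eqref{nec}.

\begin{theorem}[Realization of boundary conditions]\label{thm:real}
Let $K_0\subset D$ be compact, $\mu>0$, $S\in\cP(q_{K_0,\mu})$ and $\beta>0$. For every sufficiently small $\eps>0$ there is a conductor $K\supset K_0$, with $K\setminus K_0$ within distance $\beta$ of $\Gamma$, such that the boundary condition $S'$ of the homogeneous obstacle $(K,\eps,\mu)$ satisfies $d_\cP(S,S')<\beta$.
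\end{theorem}

By Lemma~\ref{lem:foster} we may assume that $S$ has the admittance \eqref{foster} with $q=q_{K_0,\mu}$. All fields in this section are real.

The sheet works as a circuit. Metal patches on $\Gamma$ sample the voltages along the edges of a triangulation. Transformers form the combinations $\langle e,v_i\rangle$ of these voltages, and each combination drives an inductor and a capacitor in series. Closely packed metal balls suppress all stray inductance, and the small permittivity suppresses all stray capacitance.

\subsection{A grid on the surface}

Identify $M$, by a bi-Lipschitz map, with a complex of equilateral triangles, and refine this uniformly to mesh width $h=2^{-n}$. Split each triangle into three quadrilaterals by joining the barycentre to the edge midpoints. Each quadrilateral has bilinear coordinates $(t_1,t_2)\in[0,1]^2$, with the vertex at $(0,0)$ and the barycentre at $(1,1)$.

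The set $W=\{\min(t_1,t_2)<\frac14\}$ is a connected neighbourhood of the edges. It consists of one \emph{star} $W\cap\{\max(t_1,t_2)\le\frac34\}$ for each vertex and one \emph{gap} $W\cap\{\max(t_1,t_2)>\frac34\}$ for each edge $k$. On the four quadrilaterals at the midpoint of an edge $\{t_2=0\}$ we use positively oriented coordinates $\xi=\pm4(1-t_1)$, $\eta=\pm4t_2$. The gap is $\{|\xi|<1,|\eta|<1\}$. The two sets $\{1<\pm\xi<2,|\eta|<1\}$ lie in the adjacent stars.

\begin{lemma}\label{lem:grid}
(a) For smooth $e$ there are $e_h\in X^0$ with $e_h\to e$ in $X$ such that $de_h=0$ on $W$, $e_h=0$ on the stars, and $e_h=f_k(\xi)\,d\xi$ on gap $k$.

(b) There are $v_i^h\in X^0$ with $v_i^h\to v_i$ in $X$ such that $v_i^h=0$ outside $W$ and $v_i^h=g_{ik}(\eta)\,d\eta$ on gap $k$. The functions $g_{ik}$ are bounded, and $\int_{-1}^1g_{ik}=n_{ik}/Q$ with integers $n_{ik}$ and $Q\ge1$ that depend on $h$.

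In particular, with $x_k(e)=\int_{-1}^1f_k$,
\begin{equation}\label{pair}
Q\langle e_h,v_i^h\rangle=\sum_kn_{ik}x_k(e).
\end{equation}
\end{lemma}
\begin{proof}
Define $\kappa_h,\kappa_h':M\to M$ by applying to both coordinates of every quadrilateral the function $\max(0,4t-3)$ and $\min(1,4t)$, respectively. These maps are uniformly Lipschitz and tend uniformly to the identity. The first collapses the stars to points and the gaps to edges. The second collapses each component of $M\setminus W$ to a point, and on a gap it depends only on $\eta$. So $e_h=\kappa_h^*e$ and $\kappa_h'^*v_i$ have the stated form.

Write $e=\sum a_l\,db_l$ with smooth functions $a_l,b_l$. Then $a_l\circ\kappa_h\to a_l$ uniformly and $d(b_l\circ\kappa_h)\rightharpoonup db_l$ in $L^2$, while $de_h=\kappa_h^*de$ is bounded. Hence $e_h\rightharpoonup e$ in $X^0$, and $e_h\to e$ in $X$ by compactness. The same argument applies to $\kappa_h'^*v_i$.

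To make the integrals rational, add arbitrarily small multiples of the forms
\[
\min\bigl(1,(2-|\xi|)_+\bigr)\,1_{\{|\eta|<1\}}\,d\eta\in X^0 .
\]
Finally, \eqref{pair} holds because $e_h\wedge v_i^h$ vanishes outside the gaps.
\end{proof}

\subsection{Construction of the conductor}

Enumerate the pairs $(e,s)$ with $e$ in a countable dense set of smooth forms and rational $s>0$. At stage $n$, the first $n$ pairs are called \emph{test pairs}. From now on, constants $C$ may depend on everything chosen before they appear, but never on $\eps$ or on an arbitrary field $E$.

\medskip\noindent\emph{Step 1: the slab and the stars.}
For each test pair choose $E^0\in V_{K_0}$ with
\begin{equation}\label{E0}
\gamma E^0=e_h,\qquad \mu^{-1}\|\curl E^0\|_D^2\le q(e_h)+h,\qquad E^0=e_h\ \text{ for small }z .
\end{equation}
To achieve the last property, subtract $\theta(z)e_h$ from an almost optimal field, where $\theta$ is a cut-off equal to one near $z=0$. The difference has zero trace. It can be approximated by fields that vanish near $\Gamma$, without changing it near $K_0$.

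Fix $\tau\le h$ so small that all these $E^0$ equal $e_h$ for $z<2\tau$ and that $K_0$ does not meet $\{z\le2\tau\}$. The \emph{slab} is $U_0=\Phi(W\times(0,2\tau))$. The closures of the sets $\Phi(\text{star}\times(0,\tau))$ are made conducting, and we call them stars as well. Every $E^0$ vanishes on the stars and is curl-free in $U_0$. The \emph{block} of edge $k$ is $\Phi(\{|\xi|<2,|\eta|<1\}\times(0,\tau))$. Its two \emph{ends}, where $\pm\xi>1$, lie in stars.

\medskip\noindent\emph{Step 2: rings.}
A \emph{ring} is a set $\{r\le\varrho\le\rho,\ 0\le t\le\rho\}$ in Euclidean cylindrical coordinates $(\varrho,\vartheta,t)$ with unit vectors $\mathbf e_\vartheta,\mathbf e_t$. To it we associate
\[
\lambda=\frac{\rho\log(\rho/r)}{2\pi},\qquad B=\frac{\mathbf e_\vartheta}{2\pi\varrho},\qquad
A=\frac{1_{(0,\rho)}(t)}{\rho}\min\Bigl(1,\frac{\log_+(\rho/\varrho)}{\log(\rho/r)}\Bigr)\mathbf e_t .
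\]
Direct computation gives
\begin{equation}\label{ring}
\curl A=\lambda^{-1}1_{\rm ring}B,\qquad\|B\|_{\rm ring}^2=\lambda,\qquad\|\curl A\|_{\R^3}^2=\lambda^{-1}.
\end{equation}
The \emph{meridian} is a loop through the hole of the ring, oriented so that $A$ has period one on it. For fixed $\rho$, every value $\lambda>0$ is obtained by a choice of $r$.

In disjoint balls, compactly contained in $U_0\cap\{z>\tau\}$, place the following rings:
\begin{itemize}
\item for each edge $k$ a \emph{core}, with field $A_k$ and meridian $c_k$, where $\lambda$ is so large that $\sum_kx_k(e)^2\le h\mu\lambda$ for all test pairs;
\item for each $i$ an \emph{inductor}, with field $A_i'$ and meridian $c_i'$, where $\mu\lambda=Q^2$.
\end{itemize}
Let $U$ be the slab with all rings removed. It is locally bi-Lipschitz equivalent to a half-space, and $U\cap\{z>\tau\}$ is connected. The rings remain filled with the medium.

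\medskip\noindent\emph{Step 3: wires.}
By general position in three dimensions, we can choose pairwise disjoint embedded curves in $U$ as follows.
\begin{itemize}
\item For each $k$, an arc $\alpha_k$ that is smooth in collar coordinates. It descends vertically from the end $\xi>1$ of block $k$, runs in $\{z>\tau\}$, and ascends vertically into the end $\xi<-1$. When closed up by a path through the block, it is homologous in $U$ to $c_k$. To get such an arc, run just beneath the block and add one detour around $c_k$.
\item For each $i$, a smooth loop $\beta_i$ in $\{z>\tau\}$ that contains a straight segment and is homologous in $U$ to $\sum_kn_{ik}c_k-c_i'$.
\end{itemize}
Take thin closed tubes around these curves, such that the tubes of twice the radius are still disjoint and lie in $U$. The tube around $\alpha_k$ is made conducting and is called a \emph{wire}. The tube $T_i$ around $\beta_i$ has radius $\sigma$, small compared with the straight segment. It is foliated by parallel loops $\beta_{i,y}$, $y\in\R^2$, $|y|\le\sigma$, which on the straight part are the lines at offset $y$. Define the voltage and the flux
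\[
u_i(E)=\frac1{\pi\sigma^2}\int_{|y|<\sigma}\Bigl(\oint_{\beta_{i,y}}E\Bigr)dy,\qquad
\phi_i(E)=\int_{\text{inductor }i}\curl E\cdot B .
\]

\begin{lemma}[The circuit equation]\label{lem:circuit}
There are $\Theta_i\in L^2(U)^3$ such that every $E\in H(\curl,D)$ that vanishes on the stars and wires satisfies
\[
Q\langle\gamma E,v_i^h\rangle-u_i(E)-\phi_i(E)=(\Theta_i,\curl E)_U .
\]
\end{lemma}
\begin{proof}
Write $a\approx b$ for $|a-b|\le C\|\curl E\|_U$. By the Riesz theorem it suffices to show that the left-hand side is $\approx0$.

On a bounded domain that is locally bi-Lipschitz equivalent to a half-space, $\curl$ has closed range; this follows from the compactness theorem in \cite{Pic}. So there is a curl-free field $F$ on $U$ with $\|E-F\|_U\le C\|\curl E\|_U$. In particular, the $L^2$ norm of $F$ on the stars and wires is $\approx0$. Let $x_k$ and $x_i'$ be the periods of $F$ on $c_k$ and $c_i'$.

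(a) \emph{The gaps.} In block $k$ write $F=dp$. By the Poincar\'e inequality, on the two ends $p$ differs from constants $p_k^\pm$ by functions whose $H^1$ norm is $\approx0$. Continue $p$ along the wire and apply the same inequality there. By the homology class of $\alpha_k$ we obtain $p_k^+-p_k^-\approx x_k$.

Now use \eqref{green} with $\theta=(1-z/\tau)_+$ and $v=v_i^h$. The integrand vanishes outside $W$ and over the stars, and $dv_i^h=0$ on the gaps. Hence
\[
\langle\gamma E,v_i^h\rangle\approx\frac1\tau\sum_k\int_0^\tau\!\!\int_{\text{gap }k}E_\xi\,g_{ik}
\approx\frac1\tau\sum_k\int_0^\tau\!\!\int_{-1}^1\bigl[p\bigr]_{\xi=-1}^{\xi=1}\,g_{ik}\,d\eta\,dz
\approx\frac1Q\sum_kn_{ik}x_k .
\]
The last step uses the trace theorem on the two ends.

(b) \emph{The loops.} The functional $u_i$ is bounded on $L^2(T_i)$, and $u_i(F)$ is the period of $F$ on $\beta_i$. Thus $u_i(E)\approx\sum_kn_{ik}x_k-x_i'$.

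(c) \emph{The inductors.} Let $\chi$ be a smooth cut-off that equals one near inductor $i$, is supported in the ball containing it, and vanishes near the axis. Since $B$ is curl-free off the axis, $\curl(\chi B)$ has compact support in the ball minus the ring. On that set, $F$ equals $x_i'A_i'$ plus a gradient. By \eqref{ring},
\[
\phi_i(E)\approx\int\curl E\cdot\chi B=\int E\cdot\curl(\chi B)\approx\int F\cdot\curl(\chi B)=x_i'\int\curl A_i'\cdot\chi B=x_i' .
\]
Combining (a)--(c) proves the lemma.
\end{proof}

\noindent\emph{Step 4: packing.}
Let $U'$ be the open set obtained from $U$ by removing the stars, the wires and the tubes $T_i$. By Vitali's covering theorem there are finitely many disjoint closed balls in $U'$ such that, for every $i$, the $L^2$ norm of $\Theta_i$ on the uncovered part of $U'$ is at most $h$. These balls are made conducting.

\medskip\noindent\emph{Step 5: capacitors.}
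Let $t$ be the axial coordinate on the straight part of $T_i$, with $t=0$ at its middle. For small $\eps>0$, the tube $T_i$ is made conducting except for the \emph{slice} $0<t<a_i$, where
\begin{equation}\label{ai}
a_i=\eps\,\pi\sigma^2Q^2\omega_i^2 .
\end{equation}
We require $\eps$ to be so small that $a_i<\sigma$ and that the $L^2$ norm of each $\Theta_i$ on the union of the slices is at most $h$. One more smallness condition is imposed below.

The conductor $K=K_n$ is the union of $K_0$, the stars, the wires, the balls and the cut tubes. For $E\in V_K$ and $s>0$ we write
\[
\cE_n(E)=s\eps\|E\|_D^2+(s\mu)^{-1}\|\curl E\|_D^2 .
\]

\subsection{Proof of Theorem~\ref{thm:real}}

We check the hypotheses of Lemma~\ref{lem:mosco} for each rational $s>0$. Both parts use the identity
\begin{equation}\label{series}
\min_{u+\phi=x}\bigl(s\omega_i^{-2}u^2+s^{-1}\phi^2\bigr)=y_i(s)\,x^2 .
\end{equation}

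(a) \emph{Lower bound.} Let $E\in V_K$. Then $u_i(E)=(\pi\sigma^2)^{-1}\int_{\rm slice}E\cdot\mathbf e_t$. The Cauchy--Schwarz inequality, \eqref{ai} and \eqref{ring} give
\[
\eps\|E\|^2_{\text{slice }i}\ge\frac{u_i(E)^2}{Q^2\omega_i^2},\qquad
\mu^{-1}\|\curl E\|^2_{\text{inductor }i}\ge\frac{\phi_i(E)^2}{Q^2}.
\]
With \eqref{series} this yields
\begin{equation}\label{lower}
\cE_n(E)\ge(s\mu)^{-1}\|\curl E\|^2_{D\setminus U_0}+\sum_iy_i(s)\Bigl(\frac{u_i(E)+\phi_i(E)}Q\Bigr)^2 .
\end{equation}
In $U$, $\curl E$ vanishes almost everywhere outside the slices and the uncovered part of $U'$. So Lemma~\ref{lem:circuit} gives
\begin{equation}\label{defect}
\bigl|\langle\gamma E,v_i^h\rangle-Q^{-1}(u_i(E)+\phi_i(E))\bigr|\le2h\|\curl E\|_D .
\end{equation}

Now let $\gamma E_n\rightharpoonup e$ with $\cE_n(E_n)$ bounded. Since $\mu$ is fixed, $\curl E_n$ is bounded in $L^2(D)$. By \eqref{defect} and Lemma~\ref{lem:grid}, the sum in \eqref{lower} tends to $\sum_iy_i(s)\langle e,v_i\rangle^2$.

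Pass to a subsequence with $\curl E_n\rightharpoonup b$. The volume of $U_0$ tends to zero, so $1_{D\setminus U_0}\curl E_n\rightharpoonup b$ as well. By Mazur's lemma, convex combinations of the $E_n\in V_{K_0}$ have traces that converge to $e$ and curls that converge to $b$ strongly. Since $q$ is continuous, $\mu^{-1}\|b\|_D^2\ge q(e)$. Thus $\liminf\cE_n(E_n)\ge(e,Y(s)e)$.

\medskip
(b) \emph{Upper bound.} Let $(e,s)$ be a test pair and $x_k=x_k(e)$. Choose $u_i+\phi_i=\sum_kn_{ik}x_k$ optimally in \eqref{series}, and put
\[
E^1=E^0+\sum_kx_kA_k+\sum_i\phi_iA_i' .
\]
This field has trace $e_h$, vanishes on $K_0$ and on the stars, and is curl-free in $U$. The curls of the summands have disjoint supports. By \eqref{E0} and Step~2,
\begin{equation}\label{curlen}
\mu^{-1}\|\curl E^1\|_D^2\le q(e_h)+2h+Q^{-2}\sum_i\phi_i^2 .
\end{equation}
The field $E^0$ is curl-free in $U_0$, so it has zero period on all meridians. Hence $E^1$ has period $x_k$ on $c_k$ and period $u_i$ on $\beta_i$.

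We now subtract gradients of functions with compact support in $U$ to make the field vanish on the rest of $K$. This changes neither the trace nor the curl.

\emph{Wires.} The period of $E^1$ on the closed-up arc $\alpha_k$ is $x_k$. The integral along the closing path is also $x_k$, because $E^1=e_h$ in the block. So the potential $p$ of $E^1$ in the doubled tube around $\alpha_k$ takes the same constant value in the two stars. Normalize this value to zero and subtract $\nabla(\chi p)$, where $\chi$ is a cut-off in the doubled tube that equals one on the wire. The result vanishes on the wire and still vanishes on the stars.

\emph{Cut tubes.} On the straight part of the doubled tube around $\beta_i$, with $\varrho$ the distance from the axis, let
\[
\psi_a=\min\Bigl(1,\frac{t_+}{a+(\varrho-\sigma)_+}\Bigr),\qquad0<a\le\sigma .
\]
Extend $\nabla\psi_a$ by zero to the rest of the doubled tube. This gives a curl-free field of period one. In $T_i$ it equals $\mathbf e_t/a$ for $0<t<a$ and vanishes elsewhere. Outside $T_i$ its squared $L^2$ norm is at most $C\int_0^\sigma(a+\ell)^{-1}d\ell\le C(1+|\log a|)$.

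In the doubled tube we can write $E^1=u_i\nabla\psi_a+\nabla p_a$ with $p_a=p_\sigma+u_i(\psi_\sigma-\psi_a)$. The functions $p_a$ are bounded in $L^2$ uniformly in $a$. Take $a=a_i$ and subtract $\nabla(\chi p_a)$, where the cut-off $\chi$ equals one on $T_i$. The new field is
\[
(1-\chi)E^1+\chi u_i\nabla\psi_a-p_a\nabla\chi .
\]
It vanishes on the cut tube and equals $u_i\mathbf e_t/a_i$ in the slice. Its squared $L^2$ norm outside the slices is at most $C(1+|\log\eps|)$.

\emph{Balls.} Enlarge the balls slightly, keeping them disjoint and inside $U'$. On each enlarged ball the field is $\nabla p$ with $p$ of mean zero. Subtract $\nabla(\chi p)$, with a cut-off $\chi$ equal to one on the original ball. By the Poincar\'e inequality, the $L^2$ norm on the enlarged ball grows by at most a factor $C$.

We arrive at a field $E_n\in V_K$ with $\gamma E_n=e_h$ and $\curl E_n=\curl E^1$. By \eqref{ai},
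\[
\eps\|E_n\|_D^2\le Q^{-2}\sum_i\omega_i^{-2}u_i^2+C\eps(1+|\log\eps|).
\]
The final condition on $\eps$ is that the last term be at most $h$ for all test pairs. Together with \eqref{curlen}, \eqref{series} and \eqref{pair}, this gives
\[
\cE_n(E_n)\le s^{-1}q(e_h)+\sum_iy_i(s)\langle e_h,v_i^h\rangle^2+(s+2/s)h\ \longrightarrow\ (e,Y(s)e).
\]

(c) \emph{Conclusion.} At stage $n$, all conditions on $\eps$ hold in some interval $0<\eps\le\eps_n$. By Lemma~\ref{lem:mosco}, the boundary conditions converge to $S$ for every choice of permittivities from these intervals. Hence, for large $n$, all $\eps\le\eps_n$ give $d_\cP(S,S')<\beta$. The set $K\setminus K_0$ lies in $\{z\le2h\}$, and the theorem follows. \qed

\section{Time-dependent scattering: all effective boundary conditions}\label{sec:time}

\subsection{Passage to the time domain}

For $r\ge0$, let $H_0^r(0,T;L^2)$ consist of the restrictions to $(0,T)$ of the $H^r$ functions on $\R$, with values in $L^2(\Omega)^6$, that vanish for $t<0$. By the bound of Proposition~\ref{prop:wp} and Plancherel's formula \cite[Lemma~2.1]{Lub}, $\cU(\pt)$ is a causal bounded operator on this space, uniformly in $S\in\cP$. We call $\cU(\pt)F$ the \emph{fields of $S$}. They solve \eqref{mw} with $e-j=S(\pt)(e+j)$, in the sense of Laplace transforms.

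We say that the fields of $S_n$ converge \emph{strongly} to those of $S$ if
\[
\cU_n(\pt)F\to\cU(\pt)F\quad\text{in }H_0^r(0,T;L^2)\qquad\text{for all }T,\ r\text{ and }F\in H^r_0(0,T;L^2).
\]
For $r\ge1$ this implies convergence in the energy norm, uniformly on $[0,T]$. By \eqref{mw} it also implies convergence in $H_0^{r-1}(0,T;H(\curl,\Omega)^2)$. We say that the fields converge \emph{locally} if the convergence is weak, and strong after restriction to any compact subset of $\Omega$.

\begin{lemma}\label{lem:time}
If $S_n\to S$, then the fields converge strongly. Along the subsequence of Theorem~\ref{thm:compact}, they converge locally. The fields of $S$ determine $S$.
\end{lemma}
\begin{proof}
Extend $F$ to an $H^r$ function with compact support in $[0,\infty)$. By Plancherel's formula, the squared norm of the difference of the fields is at most
\[
C_T\int_{\Re s=1}|s|^{2r}\,\|(\cU_n(s)-\cU(s))\widehat F(s)\|_\Omega^2\,|ds| .
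\]
The integrand is dominated by $4|s|^{2r}\|\widehat F(s)\|_\Omega^2$. So the first claim follows from Proposition~\ref{prop:wp}. The same argument, applied on compact subsets and to inner products with a fixed function, derives the second claim from Theorem~\ref{thm:compact}(a). The fields for all $T$ determine $\cU(s)$, and hence $S$.
\end{proof}

\subsection{Layers of fixed thickness}

\begin{theorem}[All limits of coated obstacles]\label{thm:fixed}
Let $K_0\subset D$ be compact and $\mu>0$.

(a) Every sequence of coated obstacles with conductors containing $K_0$ and permeability at most $\mu$ has a subsequence whose fields converge locally to those of a unique $S\in\cP(q_{K_0,\mu})$.

(b) For every $S\in\cP(q_{K_0,\mu})$ there are homogeneous obstacles $(K_n,\eps_n,\mu)$ with $K_n\supset K_0$ whose fields converge strongly to those of $S$.
\end{theorem}
\begin{proof}
For (a), use Theorem~\ref{thm:compact} and Lemma~\ref{lem:time}. The inequality in \eqref{nec} passes to the limit by Theorem~\ref{thm:compact}(b), because $q_{K_0,\mu}$ is weakly lower semicontinuous. Part (b) follows from Theorem~\ref{thm:real} and Lemma~\ref{lem:time}.
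\end{proof}

\subsection{Thin layers}

A \emph{layer of thickness $\delta$} is a coated obstacle whose conductor contains $K^\delta$. Put $\cP_\infty=\cP$. For smooth $\Gamma$ and $0\le m<\infty$, put
\begin{equation}\label{Pm}
\cP_m=\{S\in\cP:\ N(e)^2\le ms\,(e,j)\ \text{ whenever }s>0\text{ and }(e,j)\text{ obeys $S$ at $s$}\}.
\end{equation}

\begin{theorem}[All effective boundary conditions of thin layers]\label{thm:thin}
Let $\delta_n\to0$ and $\mu_n>0$ with $\delta_n\mu_n\to m\in[0,\infty]$. If $m<\infty$, assume that $\Gamma$ is smooth.

(a) Every sequence of layers of thickness $\delta_n$ and permeability at most $\mu_n$ has a subsequence whose fields converge locally to those of a unique $S\in\cP_m$.

(b) For every $S\in\cP_m$ there are homogeneous layers $(K_n,\eps_n,\mu_n)$ of thickness $\delta_n$ whose fields converge strongly to those of $S$.
\end{theorem}
\begin{proof}
Put $q_n=q^{\delta_n}/\mu_n$, which is the magnetostatic energy of the $n$-th layer.

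(a) Theorem~\ref{thm:compact} and Lemma~\ref{lem:time} give a limit $S\in\cP$. Let $m<\infty$ and $s>0$. For the pairs of Theorem~\ref{thm:compact}(b), Lemma~\ref{lem:static} and \eqref{nec} yield
\[
N(e_n)^2\le(1+C\delta_n)\,\delta_n\mu_n\,q_n(e_n)\le(1+C\delta_n)\,\delta_n\mu_n\,s\,(e_n,j_n).
\]
Since $N$ is weakly lower semicontinuous, $S\in\cP_m$.

(b) By Theorem~\ref{thm:real} and Lemma~\ref{lem:time}, it suffices to show that the distance from $S$ to $\cP(q_n)$ tends to zero.

If $m=0$, every pair that obeys $S$ at $s>0$ has $N(e)=0$. Then $q_n(e)=0$ by Lemma~\ref{lem:static}, so $S\in\cP(q_n)$ for all large $n$.

If $m>0$, then $\cP_m=\cP(q)$, where $q=N^2/m$ for $m<\infty$ and $q=0$ for $m=\infty$. By Lemma~\ref{lem:foster} we may assume that $S$ has the admittance \eqref{foster}. Replacing $q$ by $q_n$ in \eqref{foster} defines $S_n\in\cP(q_n)$. By Lemma~\ref{lem:static}, $q_n(e)\to q(e)$ for smooth $e$, and $\liminf q_n(e_n)\ge q(e)$ whenever $e_n\rightharpoonup e$. The finite sum in \eqref{foster} is weakly continuous. Lemma~\ref{lem:mosco} with $V_n=X$ now gives $S_n\to S$.
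\end{proof}

\begin{remark}[Impedance operators]
Let $\Gamma$ be smooth, and consider \eqref{gibc} with an operator $Z(s)$ that maps smooth currents into $X$. Then \eqref{Pm} is equivalent to \eqref{roz} for smooth $\varphi$. Indeed, $N(e)$ is the supremum of $|\int_\Gamma\varphi\cdot e|$ over the smooth divergence-free $\varphi$ of unit $L^2$ norm. Choosing the current $\varphi$ in \eqref{Pm} gives \eqref{roz}. The converse is the Cauchy--Schwarz inequality for the form of $Z(s)$.

The operator \eqref{EN} gives equality with $m=\delta\mu$. For a scalar impedance the restriction is $Z(s)\le ms$, which is the low-frequency information behind Rozanov's bound \cite{Roz}. Theorem~\ref{thm:thin} shows that no further restriction exists.

For $m=\infty$, the theorem realizes every real symmetric operator in the framework of \cite{NKL} that is of positive type for all $\Re s>0$. This includes the lossy condition $Z(s)=s^{1/2}$, although the layers are lossless. It also shows that a thin homogeneous coating on a suitably shaped conductor can imitate any coated obstacle in $D$, including empty space, over any bounded time interval and to any accuracy for a given source.
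\end{remark}

\begin{remark}[Scope]\label{rem:scope}
As in the closure theorems \cite{CS1,CS2}, the material constants are unrestricted positive numbers. Our coatings have very small permittivity, so waves travel faster in them than in the exterior medium. This cannot be avoided in general, because $\cP$ contains conditions that couple distant parts of $\Gamma$ instantaneously. We do not determine the smaller set of limits under the constraint $\eps\mu\ge1$. The construction also gives no rate of convergence and no useful bound on the complexity of the conductor.
\end{remark}

\end{document}
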